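# On Estimating Small Frequency Moments in Optimal Space and Constant Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the problem of approximating $F_p=\sum_{i=1}^n|f_i|^p$ to within a factor $1\pm\epsilon$, for fixed $0<p<2$, over a stream of $m$ updates of magnitude at most $M$. The algorithm of Kane, Nelson, Porat and Woodruff [13] uses $O(\epsilon^{-2}\log(mM)+\log\log n)$ bits and $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$ time per update. Kacham, Pagh, Thorup and Woodruff [12] reduce the time to $O(\log n)$ when $\epsilon$ is polynomially small in $n$.

We give an algorithm with $O(1)$ worst-case update time and $O(1)$ worst-case reporting time that uses $O(\epsilon^{-2}\log(2+\epsilon^2mM)+\log\log n)$ bits. This space bound is optimal for every $\epsilon$ between $\min(n,m)^{-1/2}$ and a small constant. Thus $F_1$, and every other moment with $0<p<2$, can be estimated with optimal space, update time and reporting time simultaneously.

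## 1 Introduction

A turnstile data stream is a sequence of at most $m$ updates $(i,v)$, where $i\in[n]=\{1,\ldots,n\}$ and $v$ is an integer with $|v|\le M$. The frequency vector $f\in\mathbb Z^n$ starts at zero, and the update $(i,v)$ adds $v$ to $f_i$. The $p$th frequency moment is $F_p=\sum_i|f_i|^p$. For example, if one data set is inserted and another is deleted, then $F_1$ is the $\ell_1$ distance between their histograms.

An algorithm *$\epsilon$-approximates* $F_p$ if, for every fixed stream, its output lies in $[(1-\epsilon)F_p,(1+\epsilon)F_p]$ with probability at least $2/3$. Its *space* is the number of bits it stores, including random seeds and lookup tables. Its *update time* is the time to process one update, and its *reporting time* is the time to return the estimate.

Time is measured on a word RAM with words of $\Omega(\log(nmM/\epsilon))$ bits and the usual arithmetic and bitwise operations. Seeds and tables are prepared before the stream begins. The exponent $p\in(0,2)$ is a fixed constant, and implicit constants may depend on it.

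### 1.1 Review: Previous work on space and update time

For $p=2$, the sketch of Alon, Matias and Szegedy [1] uses $O(\epsilon^{-2}\log(mM)+\log\log n)$ bits, and hashing reduces its update time to $O(1)$ [5, 24]. To our knowledge, no comparable result was known for any $p\in(0,2)$.

**Stable sketches.** Indyk [10] estimates $F_p$ from $O(\epsilon^{-2})$ inner products of $f$ with $p$-stable vectors, and Li [17] gives unbiased estimators for the same sketch. Kane, Nelson and Woodruff [14] derandomize it within $O(\epsilon^{-2}\log(mM)+\log\log n)$ bits. These algorithms change $\Omega(\epsilon^{-2})$ counters on every update.

**Heavy and light items.** Ganguly and Kar [9], and independently Nelson and Woodruff [21], estimate $F_1$ by finding the heavy items, estimating them separately, and hashing the other items into buckets of stable sketches. The algorithm of [9] takes $O(\epsilon^{-2}\log(n/\epsilon)\log(mM))$ bits and $O(\log n\log(1/\epsilon))$ update time. That of [21] takes $O(\epsilon^{-2}\log n\log(mM))$ bits and $O(\log(n/\epsilon))$ update time.

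Kane, Nelson, Porat and Woodruff [13] carry this approach to all $p\in(0,2)$, with the space of [14] and update time $O(\log^2(1/\epsilon)\log\log(1/\epsilon))$. When $m,M\le n^{O(1)}$ and $n^{-1/2}\le\epsilon\le n^{-c}$ for a constant $c>0$, Kacham, Pagh, Thorup and Woodruff [12] obtain update time $O(\log n)$ in the same space. These two are the best previous bounds known to us.

**Lower bounds.** Woodruff [26] proved that $\Omega(\epsilon^{-2})$ bits are needed. This was strengthened in [14] to $\Omega(\min\{n,m,\epsilon^{-2}\log(\epsilon^2mM)\}+\log\log n)$. As noted in [13], a gap remains when $\epsilon$ is close to $\min(n,m)^{-1/2}$. For $F_2$ on insertion-only streams with unit updates, Braverman and Zamir [4] prove the tight bound $\Theta(\epsilon^{-2}\log(\epsilon^2m))$.

**Other work.** Cosines of sketch counters are used in an estimator of [14]. Wang [25] and Pettie and Wang [22] estimate general moments through harmonic decompositions and the Lévy–Khintchine representation. The general sketch of [22] uses $O(\epsilon^{-2}\log^2n)$ bits and a random oracle.

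### 1.2 Contributions

For every fixed $p\in(0,2)$ and every $\epsilon\in(0,1/2)$, we $\epsilon$-approximate $F_p$ with $O(1)$ worst-case update and reporting time in

$$O\big(\epsilon^{-2}\log(2+\epsilon^2mM)+\log\log n\big)$$

bits (Theorem 3.12). The algorithm is a linear sketch with $O(\epsilon^{-2})$ rows and $O(1)$ nonzero entries per column, and it needs no random oracle. A small variation of the argument of [14] shows that the space is optimal whenever $\min(n,m)^{-1/2}\le\epsilon\le\epsilon_0(p)$ (Theorem 3.13).

The approach of [9, 13, 21] has two sources of non-constant time: finding the heavy items, and evaluating highly independent random variables. We avoid both. We write $|x|^p$ as an integral of the functions $1-\cos(tx)$, as in [22, 25], and split the range of $t$ instead of splitting the items. Large values of $t$ are reduced to a bounded range by scaling the items randomly, in the spirit of precision sampling [2]. The splitting point comes from a variant of the tail estimator of Nakos and Song [20].

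The main new ingredient is a hash table with six counters per bucket that estimates $\sum_i(1-\cos w_i)$. Two counters give a Richardson extrapolation that cancels the bias from collisions of pairs. The other four sample one term of a telescoping series for the remaining bias, a device from Monte Carlo simulation [18, 23]. The sampled term vanishes unless three of the four counters are nonzero, and this keeps the variance small. The series telescopes because of a symmetry of the hash family, so constant independence suffices.

## 2 Algorithm for estimating $F_p$

We describe the data structures first and then the estimator. Section 3.5 shows how to implement the random choices and the arithmetic.

*Notation.* Logarithms are to base 2, and $a\lesssim b$ means $a=O(b)$. Let $k=\Theta(\epsilon^{-2})$ be a power of 16, with a sufficiently large implicit constant. Put $R=2\log k$, and let $\Lambda$ be the least integer with $2^{p\Lambda}\ge k(mM)^2$. Define

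$$\kappa(x)=1-\cos x,\qquad c_p=\int_0^\infty\kappa(t)\,t^{-1-p}\,dt,\qquad d\nu(t)=c_p^{-1}\,t^{-1-p}\,dt .$$

The constant $c_p$ is finite because $0<p<2$. A change of variable gives

$$|x|^p=\int_0^\infty\kappa(tx)\,d\nu(t). \tag{1}$$

A *multiplier* is a random variable $Z\in\{0\}\cup\{2^\ell:0\le\ell\le2\Lambda\}$ such that

$$\Pr[Z=2^\ell]=(1\pm O(1/k))\,(1-2^{-p})\,2^{-p\ell},\qquad 0\le\ell\le2\Lambda. \tag{2}$$

**The CELLTABLE structure.** This structure sketches a vector $w\in\mathbb R^n$ using $k$ buckets. It makes four mutually independent random choices.

- Signs $\xi_i\in\{\pm1\}$, which are uniform and 6-wise independent.
- A 3-wise independent hash function $i\mapsto(h(i),u(i))\in[k]\times\{0,1\}^R$. We call $h(i)$ the *bucket* of $i$ and $u(i)$ its *address*.
- For each bucket $b$, a function $\phi_b:\{0,1\}^R\to\mathbb F_2^{R+1}$, with the following properties.
  - (P1) Each $\phi_b$ is 3-wise independent, with uniform values.
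  - (P2) For every invertible affine map $A$ of $\mathbb F_2^{R+1}$, the function $A\circ\phi_b$ has the same distribution as $\phi_b$.
  - (P3) For $b\ne b'$, the functions $\phi_b$ and $\phi_{b'}$ are independent.
- Pairwise independent *levels* $J_b\in\{0,\ldots,R-1\}\cup\{\bot\}$, where $\Pr[J_b=j]=\pi_j:=2^{-\lfloor j/2\rfloor-2}$ for $0\le j<R$.

The *label* of item $i$ is $\phi_{h(i)}(u(i))$. For a bit string $\sigma$ of length at most $R+1$, the *cell* $(b,\sigma)$ consists of the items in bucket $b$ whose label begins with $\sigma$. Let

$$y_{b,\sigma}=\sum_{i\in\text{cell }(b,\sigma)}\xi_iw_i .$$

Bucket $b$ stores $y_{b,0}$ and $y_{b,1}$. If $J_b=j\neq\bot$, it also stores the four counters $y_{b,0^j\sigma}$ for $\sigma\in\{0,1\}^2$. Each item contributes to at most two stored counters.

We keep two CELLTABLE structures with the same random choices. The first sketches $f$. The second sketches $Zf=(Z_if_i)_{i\in[n]}$, where the $Z_i$ are pairwise independent multipliers, independent of all other choices.

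**The SCALE structure.** We also keep 50 independent counters

$$W_r=\sum_i\delta_{r,i}\,Z_{r,i}\,\xi_{r,i}\,f_i,\qquad r\in[50].$$

For each $r$, the $\delta_{r,i}$ are pairwise independent bits of mean $\alpha=2^{-13}/k$, the $Z_{r,i}$ are pairwise independent multipliers, and the $\xi_{r,i}$ are 6-wise independent uniform signs. These families are independent of each other and of the tables.

The *cutoff* $T$ is the largest power of two in $[2^{-\Lambda},2^\Lambda]$ with $T\max_r|W_r|\le1$. If there is none, then $T=2^{-\Lambda}$.

### 2.1 Estimator

Let $g:\mathbb R\to\mathbb R$ be a function. Let $z_1,\ldots,z_4$ be the four sums $y_{b,0^j\sigma}$ with $\sigma\in\{0,1\}^2$, and define

$$D_{b,j}=g(z_1+z_2+z_3+z_4)-\sum_{a<c}g(z_a+z_c)+2\sum_a g(z_a).$$

The estimate of bucket $b$ is

$$X_b[g;w]=2g(y_{b,0})+2g(y_{b,1})-g(y_{b,0}+y_{b,1})+\sum_{j=0}^{R-1}\mathbf 1[J_b=j]\,\frac{2^j}{\pi_j}\,D_{b,j}. \tag{3}$$

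It is computed from the stored counters with at most 14 evaluations of $g$. Put $X[g;w]=\sum_bX_b[g;w]$. This quantity is linear in $g$, and $X[g(t\,\cdot);w]=X[g;tw]$.

**Low and high estimators.** Define

$$g_T^{\rm lo}(x)=\int_0^T\kappa(tx)\,d\nu(t),\qquad g_T^{\rm hi}(x)=\frac1{1-2^{-p}}\int_T^{2T}\kappa(tx)\,d\nu(t).$$

The estimator is

$$\hat F_p=\hat F^{\rm lo}+\hat F^{\rm hi},\qquad \hat F^{\rm lo}=X[g_T^{\rm lo};f],\qquad \hat F^{\rm hi}=X[g_T^{\rm hi};Zf].$$

The two terms estimate $F^{\rm lo}=\sum_ig_T^{\rm lo}(f_i)$ and $F^{\rm hi}=F_p-F^{\rm lo}$, respectively.

### 2.2 Maintaining the estimate

Let $G_b$ denote $X_b[g_T^{\rm lo};f]+X_b[g_T^{\rm hi};Zf]$, evaluated with the rounded functions of Lemma 3.11 below. The algorithm keeps a pointer $\beta\in\{0,\ldots,k\}$ and the sum $\Sigma=\sum_{b\le\beta}G_b$ for the current cutoff. Initially $T=2^\Lambda$, $\beta=k$ and $\Sigma=0$. An update $(i,v)$ is processed as follows.

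1. Update the counters $W_r$ and recompute $T$. If $T$ has changed, set $\beta=0$ and $\Sigma=0$.
2. Update the counters of bucket $b=h(i)$ in both tables. If $b\le\beta$, add the change in $G_b$ to $\Sigma$.
3. If $\beta<k$, increment $\beta$ and add $G_\beta$ to $\Sigma$.

A query returns $\Sigma$.

## 3 Analysis

Fix the stream up to the time of the query. If $f=0$, all counters vanish and the output is 0. We therefore assume $f\neq0$, so that $1\le F_p\le(mM)^2$. For $w\in\mathbb R^n$ and $t>0$, let

$$K(w)=\sum_i\kappa(w_i),\qquad Q(w)=\sum_i\min(1,w_i^2),\qquad S(t)=\sum_i\min(1,|tf_i|^p).$$

The function $S$ is nondecreasing, and $Q(tf)\le S(t)\le t^pF_p$. We begin with two elementary lemmas.

**Lemma 3.1** *A multiplier $Z$ has the following properties.*

*(a) $\mathsf E\min(1,x^2Z^2)\lesssim\min(1,x^p)$ for $x\ge0$.*

*(b) $\Pr[xZ\ge2]\gtrsim\min(1,x^p)$ for $x\ge2^{-\Lambda}$.*

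*(c) $\mathsf EZ^{p/2}\lesssim1$.*

**Proof** See Appendix A.

**Lemma 3.2** *Let $I_1,\ldots,I_r$ be fixed disjoint subsets of $[n]$, where $r\le3$. Let $y_a=\sum_{i\in I_a}\xi_iw_i$, where the signs are uniform and 6-wise independent. Then*

$$\mathsf E\prod_{a=1}^r\min(1,y_a^2)\le\prod_{a=1}^r\sum_{i\in I_a}\min(1,w_i^2).$$

**Proof** See Appendix A.

### 3.1 Analysis of the Table

In this section $w$ is fixed, and we write $X=X[\kappa;w]$, $X_b=X_b[\kappa;w]$ and $Q=Q(w)$. Let $\mathcal G=(\xi,h,u)$, and let

$$V_j=\sum_{b\in[k]}\ \sum_{\sigma\in\{0,1\}^j}\kappa(y_{b,\sigma}).$$

The first lemma says that, in expectation, our $k$ buckets behave like tables with at least $k^3$ cells.

**Lemma 3.3** $\mathsf E[X\mid\mathcal G]=\mathsf E[2V_{R+1}-V_R\mid\mathcal G]$.

**Proof** Fix $\mathcal G$ and a bucket $b$. Given an affine subspace of $\mathbb F_2^{R+1}$ of codimension $d$, apply $\kappa$ to the sum of $\xi_iw_i$ over the items of bucket $b$ whose label lies in the subspace. The affine group is transitive on such subspaces. By (P2), the expectation of this value depends only on $d$. Call it $e_d$, and put

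$$\rho_j=2^{j+2}e_{j+1}-2^je_j .$$

Then $\rho_j$ is the expected contribution of bucket $b$ to $2V_{j+1}-V_j$. The first three terms of (3) have expectation $4e_1-e_0=\rho_0$.

The four cells in $D_{b,j}$ correspond to subspaces of codimension $j+2$, and their union has codimension $j$. Any two points of $\mathbb F_2^2$ form an affine line, so each of the six unions of two cells corresponds to an affine subspace of codimension $j+1$. Hence

$$\mathsf E[2^jD_{b,j}\mid\mathcal G]=2^j(e_j-6e_{j+1}+8e_{j+2})=\rho_{j+1}-\rho_j .$$

Since $J_b$ is independent of $\phi_b$, we get $\mathsf E[X_b\mid\mathcal G]=\rho_0+\sum_{j<R}(\rho_{j+1}-\rho_j)=\rho_R$. Now sum over $b$. ∎

**Lemma 3.4** $\mathsf E\,\mathsf{Var}[X\mid\mathcal G]\lesssim Q^2/k+Q^3/k^2$.

**Proof** Let $\sigma_1,\ldots,\sigma_r$ be distinct strings of the same length $d$, where $r\le3$. We first show that

$$\mathsf E\prod_{a=1}^r\min(1,y_{b,\sigma_a}^2)\le\Big(\frac Q{k2^d}\Big)^r. \tag{4}$$

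Distinct items $i_1,\ldots,i_r$ all fall in bucket $b$ with probability $k^{-r}$. If two of them have the same address, they cannot lie in different cells of $b$. Otherwise, by (P1), each $i_a$ lies in cell $(b,\sigma_a)$ with joint probability $2^{-dr}$. Applying Lemma 3.2 with the cells fixed, and then averaging over the cells, gives (4).

For real numbers $z_a$, put $\zeta_a=e^{\mathrm iz_a}-1$, so that $|\zeta_a|\le2\min(1,|z_a|)$. For every index set $A$,

$$\kappa\Big(\sum_{a\in A}z_a\Big)=-\operatorname{Re}\sum_{\emptyset\ne B\subseteq A}\ \prod_{a\in B}\zeta_a. \tag{5}$$

Taking $z_1=y_{b,0}$ and $z_2=y_{b,1}$, the first three terms of (3) equal

$$\kappa(z_1+z_2)+2\operatorname{Re}(\zeta_1\zeta_2).$$

The first summand is determined by $\mathcal G$. By (4), the second has mean square $O(Q^2/k^2)$.

Next substitute (5) into $D_{b,j}$. A set $B$ of size one has coefficient $1-3+2=0$, and a set of size two has coefficient $1-1=0$. Therefore

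$$D_{b,j}=-\operatorname{Re}\sum_{|B|\ge3}\ \prod_{a\in B}\zeta_a,\qquad\text{so}\qquad D_{b,j}^2\lesssim\sum_{|B|=3}\ \prod_{a\in B}\min(1,z_a^2).$$

By (4), $\mathsf ED_{b,j}^2\lesssim8^{-j}Q^3/k^3$. The last term of (3) thus has mean square

$$\sum_{j<R}\frac{4^j}{\pi_j}\,\mathsf ED_{b,j}^2\lesssim\frac{Q^3}{k^3}\sum_{j\ge0}2^{-j+\lfloor j/2\rfloor}\lesssim\frac{Q^3}{k^3}.$$

It follows that $\mathsf E\,\mathsf{Var}[X_b\mid\mathcal G]\lesssim Q^2/k^2+Q^3/k^3$. Given $\mathcal G$, the variable $X_b$ is a function of $(\phi_b,J_b)$, and these pairs are pairwise independent. So the conditional variances add. ∎

**Lemma 3.5** *Let $\mathcal P$ be a random partition of $[n]$, independent of $\xi$, in which any two distinct items share a part with probability at most $2k^{-3}$. Let $V=\sum_{c\in\mathcal P}\kappa(\sum_{i\in c}\xi_iw_i)$. If $Q\le Ak$ for a constant $A$, then $\mathsf E|V-K(w)|=O_A(Q/\sqrt k)$.*

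**Proof** See Appendix A.

**Lemma 3.6** *If $Q(w)\le Ak$ for a constant $A$, then $\mathsf E\,|X[\kappa;w]-K(w)|=O_A(Q(w)/\sqrt k)$.*

**Proof** For $j\in\{R,R+1\}$, two distinct items share a cell of length $j$ with probability at most $k^{-1}(2^{-R}+2^{-j})\le2k^{-3}$. By Lemmas 3.3 and 3.5,

$$\mathsf E\,\big|\mathsf E[X\mid\mathcal G]-K(w)\big|\le2\,\mathsf E|V_{R+1}-K(w)|+\mathsf E|V_R-K(w)|=O_A(Q/\sqrt k).$$

By Lemma 3.4 and the Cauchy–Schwarz inequality, $\mathsf E\,|X-\mathsf E[X\mid\mathcal G]|=O_A(Q/\sqrt k)$ as well. ∎

### 3.2 Analysis of the Cutoff

Let $A_0$ be a sufficiently large constant depending only on $p$. Call a power of two $T\in[2^{-\Lambda},2^\Lambda]$ *good* if

$$S(T)\le A_0k\qquad\text{and}\qquad T^{-p}\le A_0F_p/k. \tag{6}$$

**Lemma 3.7** *The cutoff is good with probability at least $0.98$.*

**Proof** We start with the second inequality. By Lemma 3.2 with $r=1$ and Lemma 3.1(a), for every $t>0$,

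$$\Pr[\,|W_r|>1/t\,]\le\mathsf E\min(1,t^2W_r^2)\lesssim\alpha S(t)\le\alpha t^pF_p .$$

Choose $t^p=ck/F_p$ with a small constant $c$. Then $\max_r|W_r|\le1/t$ with probability at least $0.99$, and in that case $T\ge\min(t/2,2^\Lambda)$. Since $2^{-p\Lambda}\le1/k\le F_p/k$, the second inequality follows.

For the first inequality, let $T^*$ be the least power of two in $[2^{-\Lambda},2^\Lambda]$ with $S(T^*)>A_0k$. If there is none, we are done. We have $T^*>2^{-\Lambda}$, because $S(2^{-\Lambda})\le2^{-p\Lambda}F_p\le1$. It therefore suffices to show that some $|W_r|$ exceeds $1/T^*$, which forces $T<T^*$.

Fix $r$, and let $N$ count the items with $\delta_{r,i}Z_{r,i}|f_i|T^*\ge2$. By Lemma 3.1(b), $\mathsf EN\gtrsim\alpha S(T^*)$, so $\mathsf EN\ge2$ when $A_0$ is large. Pairwise independence gives $\Pr[N=0]\le1/\mathsf EN\le1/2$.

Condition on samples and multipliers for which $N\ge1$. Over the signs, $\mathsf EW_r^2\ge4/(T^*)^2$ and $\mathsf EW_r^4\le3(\mathsf EW_r^2)^2$. The Paley–Zygmund inequality gives $|W_r|>1/T^*$ with conditional probability at least $3/16$. Hence all 50 counters fail with probability at most $(29/32)^{50}<0.01$. ∎

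### 3.3 Analysis of the Low and High Estimators

The cutoff is independent of the tables and of $Z$. We may therefore fix a good value of $T$ throughout this section.

**Lemma 3.8** $|\hat F^{\rm lo}-F^{\rm lo}|\lesssim F_p/\sqrt k$ *with probability at least $0.99$.*

**Proof** By linearity,

$$\hat F^{\rm lo}-F^{\rm lo}=\int_0^T\big(X[\kappa;tf]-K(tf)\big)\,d\nu(t).$$

For $t\le T$ we have $Q(tf)\le S(T)\le A_0k$, so Lemma 3.6 applies. It gives

$$\mathsf E|\hat F^{\rm lo}-F^{\rm lo}|\lesssim\frac1{\sqrt k}\int_0^\infty Q(tf)\,d\nu(t)=\frac1{c_p}\Big(\frac1{2-p}+\frac1p\Big)\frac{F_p}{\sqrt k}.$$

Markov's inequality completes the proof. ∎

**Lemma 3.9** $|\hat F^{\rm hi}-F^{\rm hi}|\lesssim F_p/\sqrt k$ *with probability at least $0.97$.*

**Proof** Let $Y=\sum_ig_T^{\rm hi}(Z_if_i)$. We compare $Y$ first with $F^{\rm hi}$ and then with $\hat F^{\rm hi}$.

By a change of variable,

$$2^{-p\ell}\int_T^{2T}\kappa(2^\ell tx)\,d\nu(t)=\int_{2^\ell T}^{2^{\ell+1}T}\kappa(tx)\,d\nu(t).$$

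Summing over $\ell$ and using (2),

$$\mathsf E\,g_T^{\rm hi}(Z_if_i)=(1\pm O(1/k))\int_T^{2^{2\Lambda+1}T}\kappa(tf_i)\,d\nu(t).$$

The integral over $t>2^{2\Lambda+1}T$ vanishes if $f_i=0$. Otherwise it is $O(2^{-p\Lambda})=O(|f_i|^p/k)$. By (1), $|\mathsf EY-F^{\rm hi}|\lesssim F_p/k$.

The summands of $Y$ are pairwise independent, and by (6) each lies between $0$ and $O(T^{-p})=O(F_p/k)$. Thus $\mathsf{Var}\,Y\lesssim(F_p/k)\,\mathsf EY\lesssim F_p^2/k$. By Chebyshev's inequality, $|Y-F^{\rm hi}|\lesssim F_p/\sqrt k$ with probability at least $0.99$.

Lemma 3.1(a) gives $\mathsf EQ(2TZf)\lesssim S(2T)\le4A_0k$. So with probability at least $0.99$, we have $Q(tZf)\lesssim k$ for all $t\le2T$. Fix such a $Z$. By Lemma 3.6,

$$\mathsf E|\hat F^{\rm hi}-Y|\lesssim\int_T^{2T}\mathsf E\,\big|X[\kappa;tZf]-K(tZf)\big|\,d\nu(t)\lesssim\sqrt k\,T^{-p}\lesssim F_p/\sqrt k .$$

Markov's inequality adds a failure probability of $0.01$. ∎

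### 3.4 Total Error

**Theorem 3.10** *With probability at least $0.94$, the cutoff is good and $|\hat F_p-F_p|\lesssim F_p/\sqrt k$.*

**Proof** Combine Lemmas 3.7, 3.8 and 3.9 by a union bound. ∎

### 3.5 Random Bits and Arithmetic

*Reducing the universe.* Following [7], choose a random prime $q$ among the first $\lceil100m^2\log n\rceil$ primes and replace each item by its residue modulo $q$. A difference of two items has at most $\log n$ prime factors. Hence the items in the stream remain distinct with probability at least $0.99$. The analysis above is applied to the renamed stream, whose universe size $n'$ satisfies $\log n'=O(\log m+\log\log n)$.

*Hash functions on items.* For constant $r$, we use the following $r$-wise independent family from $[n']$ to $\{0,1\}^s$, as in [6]. Put $e=\binom r2\lceil\log n'\rceil$. Evaluate a uniformly random polynomial of degree less than $r$ modulo $2^{s+e}$, and keep the top $s$ bits.

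The Vandermonde determinant of $r$ distinct items is not divisible by $2^{e+1}$. So the vector of $r$ values is uniform on a subgroup containing all multiples of $2^e$, and its top bits are uniform and independent. The seed has $O(s+\log n')$ bits, and evaluation takes $O(1)$ time for the values $s=O(\log(kmM))$ that we need. This supplies the signs, buckets, addresses and samples, and the random bits for the multipliers.

*Levels.* Hash $b$ pairwise independently to $R/2+1$ bits. If the first $R/2$ bits are all zero, set $J_b=\bot$. Otherwise let $J_b$ be twice the number of leading zeros plus the last bit. Then $\Pr[J_b=j]=\pi_j$. The position of the leading one of a word can be found in $O(1)$ time [8].

*Labels.* Split $b$ into 4 characters $b_a$ and an address $u$ into 8 characters $u_c$, each of $\frac14\log k$ bits. Store 32 tables $\Gamma_{a,c}$, each with $\sqrt k$ independent uniform entries from $\mathbb F_2^{R+1}$, and set

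$$\phi_b(u)=\bigoplus_{a=1}^4\bigoplus_{c=1}^8\Gamma_{a,c}[b_a,u_c].$$

For fixed $b$ this is simple tabulation hashing, which is 3-wise independent. This is (P1).

Applying an invertible linear map to all entries preserves their joint distribution, and so does adding a fixed vector to all entries of $\Gamma_{1,1}$. This gives (P2).

If $b\neq b'$, choose $a$ with $b_a\ne b'_a$. The entries $\Gamma_{a,c}[b_a,\cdot]$ are not used by $\phi_{b'}$. Given all other entries, they make the eight character tables of $\phi_b$ uniform and independent. This gives (P3).

*Arithmetic.* The remaining computations use small lookup tables.

**Lemma 3.11** *With $O(\sqrt k\log k+\log(mM))$ precomputed bits, each of the following can be done in $O(1)$ time.*

*(a) Convert $O(\log(kmM))$ uniform bits into a multiplier.*

*(b) Given an integer $y$ of $O(\log(kmM))$ bits and a power of two $T\in[2^{-\Lambda},2^\Lambda]$, compute $g_T^{\rm lo}(y)$ with error $O(k^{-5}(1+T^{-p}+|y|^p))$, and $g_T^{\rm hi}(y)$ with error $O(k^{-5}(1+T^{-p}))$. The results are deterministic, are integer multiples of $k^{-5}$, and vanish at $y=0$.*

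**Proof** See Appendix A.

### 3.6 Space, Update Time and Reporting Time

We use the variable-bit-length arrays of Blandford and Blelloch [3], as is done in [15]. They store $N$ bit strings, each of $O(\log N)$ bits, in $O(N+\text{total length})$ bits, with $O(1)$ worst-case time for reading or writing an entry. They are needed only when $mM<k^2$.

**Theorem 3.12** *Fix $0<p<2$. For all $n,m,M$ and $0<\epsilon<1/2$, there is a one-pass turnstile algorithm that uses*

$$O\big(\epsilon^{-2}\log(2+\epsilon^2mM)+\log\log n\big)$$

*bits and has $O(1)$ worst-case update time and reporting time. For every stream and every fixed query time, its output is within $\epsilon F_p$ of $F_p$ with probability at least $0.9$.*

**Proof** *Time.* An update evaluates $O(1)$ hash functions, changes at most 54 counters, and evaluates $O(1)$ values $G_b$. All numbers have $O(\log(kmM)+\log\log n)$ bits after the universe reduction. The weights $2^j/\pi_j$ are integers, so $\Sigma$ is maintained exactly and rounding errors do not accumulate over time. A query reads $\Sigma$.

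*Space.* Everything except the $12k$ table counters takes $O(\sqrt k\log k+\log(mM)+\log\log n)$ bits. Since $\log(mM)\le\log k+\log(2+mM/k)$, this is within the bound.

Each table counter has absolute value at most $2^{2\Lambda}mM$, and so has $O(\log(kmM))$ bits. If $mM\ge k^2$, this is $O(\log(2+mM/k))$, and an ordinary array suffices.

Suppose that $mM<k^2$, so that each counter has $O(\log k)$ bits. Let $a_i$ be the sum of $|v|$ over all updates to item $i$. These are integers with $\sum_ia_i\le mM$. Since $p/2<1$ and each item contributes to at most two counters per table, at all times

$$\sum_{\text{counters }y}|y|^{p/2}\le2\sum_i\big(1+Z_i^{p/2}\big)a_i .$$

By Lemma 3.1(c), the right side is $O(mM)$ with probability at least $0.99$. In that case, concavity of the logarithm gives

$$\sum_y\log(2+|y|)\lesssim\sum_y\log(2+|y|^{p/2})\lesssim k\log(2+mM/k).$$

We keep the counters in a variable-bit-length array, track their total length, and declare failure if it exceeds this bound. The space bound then holds on every execution.

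*The pointer.* The cutoff changes only on an update to an item with $\delta_{r,i}=1$ for some $r$. The probability that this happens among the last $k$ updates is at most $50k\alpha<0.01$. If it does not happen, then $\beta=k$, and the output is $\sum_{b\in[k]}G_b$.

*Rounding.* Since $2^j/\pi_j\le4k^3$, the absolute values of the coefficients in $X$ sum to $O(k^4)$. Fix a good $T$ and all choices other than $\xi$. Every argument $y$ of $g_T^{\rm lo}$ is a signed sum of frequencies, so

$$\mathsf E|y|^p\le(\mathsf Ey^2)^{p/2}\le F_2^{p/2}\le F_p .$$

By Lemma 3.11 and (6), $\mathsf E|\sum_bG_b-\hat F_p|\lesssim F_p/k$. Hence the rounding error is $O(F_p/k)$ with probability at least $0.99$.

*Total.* Theorem 3.10 fails with probability at most $0.06$. The universe reduction, the space bound, the pointer and the rounding each add at most $0.01$. Otherwise the error is $O(F_p/\sqrt k)$, which is at most $\epsilon F_p$ by the choice of $k$. ∎

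### 3.7 Optimality

The next theorem shows that the space in Theorem 3.12 cannot be reduced, whatever the running time. When $\epsilon^{-2}\log(2+\epsilon^2mM)\le\min(n,m)$, it is essentially the bound of [14]. We cover the remaining range by placing all the scales of that construction in the same coordinates.

**Theorem 3.13** *Fix $0<p<2$. There is $\epsilon_0>0$ such that, for $\min(n,m)^{-1/2}\le\epsilon\le\epsilon_0$, every one-pass turnstile algorithm that $\epsilon$-approximates $F_p$ uses $\Omega(\epsilon^{-2}\log(2+\epsilon^2mM)+\log\log n)$ bits.*

**Proof** See Appendix A.

## 4 Conclusion

For each fixed $p\in(0,2)$ and $\min(n,m)^{-1/2}\le\epsilon\le\epsilon_0(p)$, the space complexity of estimating $F_p$ in turnstile streams is $\Theta(\epsilon^{-2}\log(2+\epsilon^2mM)+\log\log n)$. This space is attained with constant worst-case update and reporting time.

Taking the median of independent copies reduces the failure probability to $\delta$ and multiplies all three resources by $O(\log(1/\delta))$. We do not claim that the resulting dependence of the time on $\delta$ is optimal. We have also not optimized the constants, which grow as $p$ approaches $0$ or $2$.

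## A Proofs

**Proof of Lemma 3.1** Since $k$ is large, (2) gives $\Pr[Z=2^\ell]=\Theta(2^{-p\ell})$ for $0\le\ell\le2\Lambda$.

Part (a) is immediate for $x=0$ and for $x\ge1$. For $0<x<1$, the expectation is at most a constant times

$$\sum_{2^\ell\le1/x}x^22^{(2-p)\ell}+\sum_{2^\ell>1/x}2^{-p\ell}\lesssim x^p .$$

For (b), the least $\ell\ge0$ with $2^\ell x\ge2$ satisfies $\ell\le\Lambda+1\le2\Lambda$ and $2^{-\ell}\ge\min(1,x/4)$. For (c), $\mathsf EZ^{p/2}\lesssim\sum_\ell2^{-p\ell/2}\lesssim1$. ∎

**Proof of Lemma 3.2** Let $N_a$ be the number of $i\in I_a$ with $|w_i|>1$, and let $s_a$ be the signed sum over the other items of $I_a$. Then $\min(1,y_a^2)\le N_a+s_a^2$.

The product $\prod_a(N_a+s_a^2)$ has degree at most 6 in the signs, so its expectation is the same as for fully independent signs. The sets are disjoint, so this expectation is $\prod_a(N_a+\mathsf Es_a^2)$, which is the stated bound. ∎

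**Proof of Lemma 3.5** Put $\eta=2k^{-3}$ and $H=\{i:|w_i|>k^{-1/4}\}$. Then $|H|\le Q\sqrt k$. Let $Q'=\sum_{i\notin H}w_i^2$, so that $Q'\le Q$ and $\sum_{i\notin H}w_i^4\le Q/\sqrt k$.

For a part $c$, let $y_c$ be its signed sum, let $s_c$ be the signed sum over $c\setminus H$, and let $n_c=|c\cap H|$. Consider

$$E_c=\Big|\kappa(y_c)-\kappa(s_c)-\sum_{i\in c\cap H}\kappa(w_i)\Big| .$$

The function $\kappa$ is even and 1-Lipschitz, vanishes at $0$, and takes values in $[0,2]$. Hence:

- $E_c=0$ if $n_c=0$;
- $E_c\le2|s_c|$ if $n_c=1$;
- $E_c\le2(n_c+1)\le6\binom{n_c}2$ if $n_c\ge2$.

For $i\in H$, the part $c(i)$ containing $i$ satisfies $\mathsf Es_{c(i)}^2\le\eta Q$. Therefore

$$\mathsf E\sum_cE_c\le2|H|\sqrt{\eta Q}+3\eta|H|^2=O_A(Q/\sqrt k).$$

It remains to compare $\sum_c\kappa(s_c)$ with $\sum_{i\notin H}\kappa(w_i)$. Since $|\kappa(x)-x^2/2|\le x^4/24$, their difference is at most

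$$\frac12\Big|\sum_cs_c^2-Q'\Big|+\frac1{24}\sum_cs_c^4+\frac1{24}\sum_{i\notin H}w_i^4 .$$

By 4-wise independence of the signs,

$$\mathsf E\Big(\sum_cs_c^2-Q'\Big)^2\le2\eta Q^2,\qquad \mathsf E\sum_cs_c^4\le\sum_{i\notin H}w_i^4+3\eta Q^2 .$$

So each of the three terms has expectation $O_A(Q/\sqrt k)$. ∎

**Proof of Lemma 3.11** *Smooth functions.* Consider a function on an interval of length $O(k^{1/4})$ whose 25th derivative is $O(1)$ and whose lower derivatives are $k^{O(1)}$. Store its Taylor polynomials of degree 24 on a grid of spacing $k^{-1/4}$, with coefficients rounded to $O(\log k)$ bits. This takes $O(\sqrt k\log k)$ bits and gives evaluation in $O(1)$ time with error $O(k^{-6})$.

We build such tables for $\log x$ on $[1,2]$, for $2^x$ on $[0,1]$, for $\sin$ and $\cos$ on $[0,2\pi]$, and for $g_1^{\rm lo}$ on $[0,k^{1/4}]$. The last function qualifies because its derivatives of order at least 2 are bounded by $\int_0^1t^2\,d\nu(t)=O(1)$. We also store $p$, $1/p$, $2\pi$ and $O(1)$ other constants to $O(\log(kmM))$ bits.

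Separating the leading bit of the argument, we can now compute $\log x$ with absolute error $O(k^{-6})$, and $x^{\pm p}$ with relative error $O(k^{-6})$, for every positive dyadic rational $x$ of $O(\log(kmM))$ bits.

*(a)* Let $s=\lceil2p\Lambda\rceil+\log k$, and let $U$ be uniform in $[2^s]$. Compute $(s-\log U)/p$ to within $1/k$. Let $\ell$ be the floor of the result, or $0$ if the result is negative. Return $2^\ell$ if $\ell\le2\Lambda$, and $0$ otherwise.

Up to a factor $2^{\pm p/k}$ at each endpoint, the outcome $\ell$ corresponds to $U/2^s\in(2^{-p(\ell+1)},2^{-p\ell}]$. Its probability is therefore

$$(1\pm O(1/k))(1-2^{-p})2^{-p\ell}\pm O(2^{-s}).$$

Since $2^{-s}\le2^{-p\ell}/k$ for $\ell\le2\Lambda$, this gives (2).

*(b)* Let $\gamma(x)=\int_1^\infty\kappa(tx)\,d\nu(t)$, which is a bounded function. Then

$$g_T^{\rm lo}(y)=|y|^p-T^{-p}\gamma(T|y|),\qquad g_T^{\rm hi}(y)=\frac{T^{-p}}{1-2^{-p}}\Big(\gamma(T|y|)-2^{-p}\gamma(2T|y|)\Big).$$

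It suffices to compute $\gamma(x)$ with error $O(k^{-5})$ and to round the final results to multiples of $k^{-5}$. For $y=0$ we return $0$.

For $x\le k^{1/4}$, use $\gamma(x)=x^p-g_1^{\rm lo}(x)$. For $x>k^{1/4}$, integrating by parts 24 times gives

$$c_p\gamma(x)=\frac1p-\operatorname{Re}\int_1^\infty e^{\mathrm itx}t^{-1-p}\,dt=\frac1p-\operatorname{Re}\Big(e^{\mathrm ix}\sum_{r=1}^{24}a_rx^{-r}\Big)+O(k^{-6}),$$

where the constants $a_r$ depend only on $p$. If $x>k^6$, the sum is $O(k^{-6})$ and is dropped. Otherwise, reduce $x$ modulo $2\pi$ and use the tables for $\sin$ and $\cos$. ∎

**Proof of Theorem 3.13** For the term $\log\log n$, Alice makes the update $(i,1)$ and Bob makes the update $(i',-1)$. Then $F_p=0$ exactly when $i=i'$. Equality on $[n]$ has private-coin communication complexity $\Omega(\log\log n)$ [16].

For the main term we reduce from augmented indexing, as in [14], using the majority encoding of [11]. In augmented indexing, Alice holds a string of bits, and Bob holds an index and all the later bits. Bob must recover the indexed bit from one message. Any public-coin protocol with success probability at least $0.6$ needs a message of length linear in that of the string [19, 14].

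*Parameters.* Let $C$ be a large integer constant, and then let $c>0$ be a sufficiently small constant. Let $d$ be the largest odd integer not exceeding $c\epsilon^{-2}$, and choose $\epsilon_0$ so that $d\ge1$. Put $N=Cd$, so that $N\le\epsilon^{-2}/100\le\min(n,m)/100$. Let $t$ be the largest integer with $8^t\le M\lfloor m/(2N)\rfloor$. Then $t\ge1$ and $t=\Omega(\log(2+\epsilon^2mM))$.

*The stream.* Alice holds blocks $a^0,\ldots,a^{t-1}\in\{\pm1\}^d$. Bob wants the bit $a^j_e$ and knows all blocks $a^{j'}$ with $j'>j$. The players share independent uniform vectors $r^{l}_i\in\{\pm1\}^d$, for $0\le l<t$ and $i\in[N]$. Define

$$x^l_i=\operatorname{sgn}\langle a^l,r^l_i\rangle,\qquad y_i=(r_i^j)_e .$$

Alice inserts $\sum_l8^lx^l$ and sends the memory state. Bob subtracts $8^jy+\sum_{l>j}8^lx^l$. Together they use at most $2N\lceil8^t/M\rceil\le m$ updates. The resulting frequencies are

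$$f_i=8^j(x_i^j-y_i+\tau_i),\qquad \tau_i=\sum_{l<j}8^{l-j}x_i^l .$$

The variable $\tau_i$ is symmetric, satisfies $|\tau_i|\le1/7$, and is independent of $(x_i^j,y_i)$. Its distribution depends only on $j$. Moreover,

$$\Pr[x_i^j\neq y_i]=\frac{1-a_e^j\theta}2,\qquad \theta=2^{-(d-1)}\binom{d-1}{(d-1)/2}\ge\frac1{\sqrt{2d}} .$$

*Decoding.* It follows that $8^{-jp}F_p$ is a sum of $N$ independent variables in $[0,5]$, each with mean $\mu-a_e^j\theta\Delta/2$, where

$$\mu=\tfrac12\big(\mathsf E|2+\tau_i|^p+\mathsf E|\tau_i|^p\big),\qquad \Delta=\mathsf E|2+\tau_i|^p-\mathsf E|\tau_i|^p\ge1-7^{-p}.$$

Bob knows $\mu$. By Chebyshev's inequality, the sum is within $25\sqrt N$ of its mean with probability at least $0.99$. A correct estimate of $F_p$ adds an error of at most $5\epsilon N$. By the choice of $C$ and $c$,

$$25\sqrt N+5\epsilon N<N\theta\Delta/2 .$$

So Bob recovers $a_e^j$ with probability at least $2/3-0.01>0.6$, by comparing $8^{-jp}$ times the estimate with $N\mu$. The memory state therefore has $\Omega(dt)=\Omega(\epsilon^{-2}\log(2+\epsilon^2mM))$ bits. ∎
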